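# The homotopy type of the space of closed locally convex curves in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy type of the space of closed locally convex curves in $S^n$ and $\mathbb{RP}^n$ for all $n\ge2$. It is obtained by gluing an explicit complex variety to the loop space of the orthogonal group. We deduce the integral homology and solve the classification problem of Saldanha and Shapiro. We also show that the wedge-of-spheres pattern known for $n=2,3$ fails for every $n\ge4$.

## 1. Results

Put $N=n+1\ge3$. For $z\in \mathrm{Spin}_N$, let $\mathcal L(z)$ be the space of positive locally convex curves in $S^n$ whose lifted Frenet frame runs from $1$ to $z$. Let $\mathcal Q\subset\mathrm{Spin}_N$ be the group of order $2^N$ covering the diagonal matrices, and let $Z\subset\mathcal Q$ be the centre of $\mathrm{Spin}_N$. Closed curves in $\mathbb{RP}^n$ correspond to $z\in Z$, and closed curves in $S^n$ to $z=\pm1$.

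Saldanha and Shapiro [SS] showed that each $\mathcal L(z)$ is homeomorphic to one with $z\in\mathcal Q$. They asked how many of these spaces are distinct, and they singled out the homotopy type for closed curves as the most interesting problem.

### Previous results

- The connected components are known (Little [L], M. Shapiro [Sh]).
- For $n=2$, Saldanha [Sa] proved that the two spaces with $z\in Z$ are equivalent to $\Omega S^3\vee S^0\vee S^4\vee\cdots$ and $\Omega S^3\vee S^2\vee S^6\vee\cdots$. The other spaces with $z\in\mathcal Q$ are equivalent to $\Omega S^3$.
- Goulart and Saldanha [GS] proved that all components are simply connected, and that $\mathcal L(z)\simeq\Omega\mathrm{Spin}_N$ for $z\in\mathcal Q\setminus Z$. They built a CW model whose attaching maps are explicit in low dimensions.
- For $n=3$ and $z\in Z$, Alves, Goulart and Saldanha [AGS] showed that $\mathcal L(z)$ is a wedge of $\Omega\mathrm{Spin}_4$ with explicit spheres.

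To my knowledge, neither the homotopy type nor the Betti numbers of the space of closed curves were known for any $n\ge4$. The proofs below do not use [GS] or [AGS].

### The model

Let $K$ be $SO_N$ modulo its centre. Let $\Omega K$ be the space of continuous loops $g(x)$, $|x|=1$, with $g(1)=1$. Its components are indexed by $Z$. Call a loop *polynomial* if it is a Laurent polynomial in the adjoint representation.

Let $\mathfrak p$ be the space of traceless complex symmetric $N\times N$ matrices. Let $F$ have entries $F_{j+1,j}=\sqrt{j(N-j)}$ and zeros elsewhere. Put
$$E=F^T,\qquad H=[E,F],\qquad e=E+F+iH\in\mathfrak p .$$
The matrix $e$ is nilpotent with a single Jordan block. Define
$$X=\{\,g\in\Omega K\text{ polynomial}:\ g\,e\,g^{-1}\in x\,\mathfrak p[x]\,\}.$$
This is an affine Springer fibre for the symmetric pair $(SL_N,SO_N)$. It is a locally finite union of complex projective varieties.

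For $h\ge0$, let $X_{>h}\subset X$ be the set where $ge^ng^{-1}$ vanishes at $x=0$ to order greater than $n+h$. Define
$$\widehat X_h=\text{homotopy pushout of }\ X\leftarrow X_{>h}\to\Omega K,\qquad \widehat X=\operatorname{holim}_h\widehat X_h .$$
The map $\widehat X\to\widehat X_h$ is $h$-connected, so in any range of dimensions no limit is needed.

Put $m=\lfloor N/2\rfloor$. For $k\in\mathbb Z_{\ge0}^m$ set
$$d(k)=\sum_{j<N/2}(4j-2)k_j+(N-2)k_{N/2},\qquad z(k)=z_0\,(-1)^{\sum_{j<N/2}jk_j}\,\zeta^{k_{N/2}} .$$
The terms with $k_{N/2}$ occur only for even $N$. Here $z_0\in Z$ is the endpoint of the closed convex curves in $\mathbb{RP}^n$, and $\zeta$ is a lift of $-I$ specified in §4.

**Theorem A.** *For every $n\ge2$, the space $\bigsqcup_{z\in Z}\mathcal L(z)$ is weakly homotopy equivalent to $\widehat X$, with $\mathcal L(z)$ corresponding to the part over the component $z$ of $\Omega K$.*

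*In particular, up to homotopy, $\mathcal L(z)$ is obtained from $\Omega\mathrm{Spin}_N$ by attaching one cell of dimension $d(k)$ for each $k$ with $z(k)=z$. Its integral homology is free, with Poincaré series*
$$P_{\Omega\mathrm{Spin}_N}(t)+\sum_{z(k)=z}t^{d(k)} .$$

**Corollary B** (Problem 1 of [SS]). *The spaces $\mathcal L(z)$, $z\in\mathrm{Spin}_N$, form exactly 3 homeomorphism classes for even $n$, and exactly 5 for odd $n\ge5$. With the final frame prescribed in $SO_N$, there are exactly 2 classes for even $n$ and 3 for odd $n$.*

**Corollary C.** *For $n\ge4$, the space $\mathcal L(z_0)$ is not homotopy equivalent to a wedge of $\Omega\mathrm{Spin}_N$ with spheres.*

### Method

In §§2–3 we compute the Betti numbers of the curve spaces by induction on $n$. In §4 we compute those of $\widehat X$, independently, and find the same numbers. In §§5–6 we use harmonic maps to construct a map to $\widehat X$ that is onto in homology.

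Adding loops to curves goes back to Little, and Lemma 2(c) adapts the proof of Theorem 2 of [SS]. The paving in §4 is in the spirit of Goresky, Kottwitz and MacPherson. The scaling of Higgs fields in §5 is Hitchin's idea.

A *family* always means a continuous map from a finite complex.

## 2. Two flexibility lemmas

Let $J_j$ be the skew matrix with $(j+1,j)$ entry $1$, $(j,j+1)$ entry $-1$, and zeros elsewhere. We use three facts from [SS].

- Frenet frames of locally convex curves are the paths in $SO_N$ with logarithmic derivative $\sum c_jJ_j$, where all $c_j>0$.
- The nonconvex curves in any $\mathcal L(z)$ form a connected set (Fact 1 there, from [Sh]).
- The spaces $\mathcal L(z)$ are Hilbert manifolds, so weakly equivalent ones are homeomorphic.

**Lemma 1.** *Let $p:A\to A'$ be a continuous affine map with dense image, from a convex subset of a Fréchet space to a convex subset of a normed space. If $U\subset A'$ is open, then $p^{-1}(U)\to U$ is a weak equivalence.*

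*Proof.* Take $\varphi:D^j\to U$ with a lift on $\partial D^j$. Extend the lift to a map into $A$, by convexity. Near the boundary this is an approximate lift of $\varphi$. Near any interior point there is a constant approximate lift. Combine these by a partition of unity. The projection of the result is linearly homotopic to $\varphi$ in $U$, relative to the boundary. ∎

The endpoint map is a submersion, so such approximations can be corrected to keep a prescribed endpoint. We may therefore take the curves in $\mathcal L(z)$ to be smooth, and smoothly closed if $z\in Z$ (compare [SS, §1]).

Let $B$ be the group of upper triangular matrices with positive diagonal. Let $\mathcal B\subset GL_N^+(\mathbb R)$ be the set where all leading principal minors are nonzero. It has $2^{N-1}$ contractible components. The space $\mathcal P_N$ of continuous paths from $B$ to $\mathcal B$ is therefore equivalent to $2^N$ copies of $\Omega\mathrm{Spin}_N$.

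For a piecewise constant function $\sigma:[0,1]\to\{\pm1\}^{N-1}$, let $\mathcal J_\sigma$ consist of the absolutely continuous $Y\in\mathcal P_N$ such that $A=Y^{-1}Y'$ is Hessenberg (zero below the subdiagonal) and $\sigma_jA_{j+1,j}\ge0$. Topologize it by $Y(0)$ and by $A\in L^1$. Gram–Schmidt splits off a contractible factor, so we may work with orthogonal paths.

Fix a closed locally convex curve with initial frame $I$. Let $\xi$ be this curve traversed twice. It is nonconvex, and its Frenet frame is null-homotopic.

**Lemma 2.** *Let $N\ge3$.*

*(a) The maps $\mathcal J_\sigma\to\mathcal P_N$ and $\mathcal L(z)\to\Omega\mathrm{Spin}_N$ are onto in homology.*

*(b) For $\sigma\equiv+$, the kernel of the first map is annihilated by prefixing $\xi$ to all paths.*

*(c) If $\sigma$ is not constant, then $\mathcal J_\sigma\to\mathcal P_N$ is a weak equivalence.*

*Proof.* Call the maximal intervals on which $\sigma$ is constant *pieces*. Conjugation by a diagonal sign matrix transports constructions with positive paths to any piece.

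Let $\chi$ be a smooth function equal to $0$ near the start and $1$ near the end. For $Q\in SO_N$ near $I$, the curve $\exp(\chi(t)\log Q)\xi(t)$ is locally convex. Its frame $\Xi_Q$ runs from $I$ to $Q$.

Given a family $\alpha$ of continuous paths, cut each piece into $l\gg0$ equal steps. On each step $[a,b]$, replace $\alpha$ by $\alpha(a)\Xi_{\alpha(a)^{-1}\alpha(b)}$. This gives a family $\alpha^{[l]}$ in $\mathcal J_\sigma$.

Now follow $\alpha$ up to time $c\in[a,b]$ and then follow $\alpha(c)\Xi_{\alpha(c)^{-1}\alpha(b)}$. As $c$ increases, $\alpha^{[l]}$ is deformed to $\alpha$ with $l$ copies of $\xi$ inserted in each piece. Inserted loops can be slid along their piece. These deformations fix endpoints, and they stay in $\mathcal J_\sigma$ if $\alpha$ does. Thus every family is homotopic to one in $\mathcal J_\sigma$ with the same endpoints, which proves (a). We also obtain:

(∗) If a family in $\mathcal J_\sigma$ extends over a larger finite complex in $\mathcal P_N$, then, after inserting $l\gg0$ copies of $\xi$ in each piece, it extends in $\mathcal J_\sigma$.

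Since $\xi^l$ and $\xi$ lie in the same component of $\mathcal L(1)$, this proves (b).

For (c), it remains to show that these insertions do not change the homotopy class of a family in $\mathcal J_\sigma$. On each side of each junction, insert a fixed short arc $\beta$ satisfying the strict sign conditions. This is possible because $\mathcal B$ is open.

Choose $j$ such that $\sigma_j$ changes at the junction. At the end of the left piece, rotate through an angle $\vartheta$ in the permitted direction $\pm J_j$. At the start of the right piece, rotate back. Increase $\vartheta$ from $0$ to $4\pi$. After sliding, each side contains $\beta$ followed by a $4\pi$-rotation $\lambda$.

Perturb $\lambda$ to satisfy the strict inequalities, and restore the endpoint by modifying $\beta$ with a cutoff as above. The resulting curve is not convex. Indeed, let $\Gamma$ be its frame and let $t_0$ be an interior time of $\beta$. The lower left $j\times j$ minor of $\Gamma(t_0)^{-1}\Gamma(t)$ changes sign along $\lambda$. A zero of this minor gives a hyperplane with total contact at least $N$ at $t_0$ and $t$.

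By connectedness of the nonconvex curves, $\beta\lambda$ deforms to $\beta\xi^l$ with fixed endpoints, for any $l\ge1$. So the insertions can be made by a homotopy. Now (∗) gives injectivity on components and homotopy groups. Surjectivity was shown above. ∎

## 3. The Betti numbers of the curve spaces

Homology in this section has coefficients in an arbitrary field.

Let $\mathcal M_N$ be the space of smooth $y:[0,1]\to\mathbb R^N$ whose Wronski matrix $Y=(y,y',\dots,y^{(n)})$ lies in $\mathcal P_N$. The leading minors of $Y$ are the Wronskians $W_j=W(y_1,\dots,y_j)$.

The smooth paths in $\mathcal J_+$ whose logarithmic derivative has positive subdiagonal are exactly the products $Yb$, with $Y\in\mathcal M_N$ and $b$ a smooth path in $B$. Hence $\mathcal M_N\simeq\mathcal J_+$ by Lemma 1.

**Lemma 3.** $\mathcal M_N\simeq\bigsqcup_{z\in\mathcal Q}\mathcal L(z)$.

*Proof.* Consider flags of function spaces $V_j=\langle y_1,\dots,y_j\rangle$ with $W_N$ nowhere zero. On an interval where no $W_j$ vanishes, the flag is determined by the functions $\phi_j=W_j'/W_j$, and these are arbitrary. Indeed,
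$$V_j=\ker(\partial-\phi_j+\phi_{j-1})\cdots(\partial-\phi_1).$$
So two flags can be *spliced* on such an interval by interpolating the $\phi_j$, and the choices form a convex set.

Up to contractible factors, $\mathcal M_N$ is the space of flags with all $W_j\ne0$ at both ends. Likewise $\bigsqcup\mathcal L(z)$ is the space of flags for which $V_j$ vanishes to order $N-j$ at both ends: take $V_j$ to be spanned by the last $j$ coordinates of the curve.

Restricting a family of the second kind to $[\eta,1-\eta]$, for small $\eta$, gives a family of the first kind. Conversely, we can splice the germ of the flag $\langle t^{N-1},\dots,t^{N-j}\rangle$ onto both ends. These operations are inverse up to homotopy, because the dilations $t\mapsto ct$, $c\to0$, contract all end germs of the second kind to this one. ∎

Call $Y$ *standard* if, near both ends, it is lower triangular and $Y^{-1}Y'$ is the lower shift matrix. In $\mathcal M_N$ this means that all $\phi_j$ vanish near the ends. Splicing makes any family standard without moving the zeros of the $W_j$.

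Standard paths can be concatenated: follow $Y$ by $Y(1)\widetilde Y(0)^{-1}\widetilde Y$ and rescale time. The same applies in $\mathcal P_N$, and in the space $\mathcal F$ below, since their end conditions have contractible components. Thus
$$R_N=\ker\big(H_*(\mathcal M_N)\to H_*(\mathcal P_N)\big)=H_{*+1}(\mathcal P_N,\mathcal M_N)$$
is a ring. We may take $\xi$ standard, by replacing it near its base point by its Taylor polynomial of degree $n$. By Lemma 2(b), $\bar1=1-[\xi]$ is a left unit of $R_N$.

**Proposition 4.** *The Poincaré series of $R_N$ is $\sum_k t^{d(k)}$. All components of $\mathcal M_N$ are simply connected.*

*Proof.* For $N=3$ this is Saldanha's theorem. Let $N\ge4$, argue by induction, and write $\mathcal M=\mathcal M_N$.

**Step 1. The first coordinate.** Let $\mathcal Y$ be the space of smooth functions $f$ with $f(0)>0$, $f(1)\ne0$ and no zero of order $\ge N$. Put $w_i=(f,f',\dots,f^{(i)})$.

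Vassiliev's theorem [V] says that, for $N\ge4$, the map $f\mapsto w_n$ is a weak equivalence to the corresponding space of paths in $\mathbb R^N\setminus0$. Taking the first row is a fibration from $\mathcal P_N$ to that path space. Hence
$$\mathcal F=\{(f,Y)\in\mathcal Y\times\mathcal P_N:\ Y\text{ has first row }w_n\}$$
is weakly equivalent to $\mathcal P_N$. It contains $\mathcal M$, via $f=y_1$.

Stratify $\mathcal Y$ by the ordered list $\nu=(\nu_1,\dots,\nu_r)$ of multiplicities of the zeros of $f$. The stratum $\nu$ is a contractible submanifold of codimension $\sum(\nu_i-1)$. Normal coordinates are $f^{(j)}(t_i)/f^{(\nu_i)}(t_i)$ for $j\le\nu_i-2$, where $t_i$ is the nearby zero of $f^{(\nu_i-1)}$. Order the strata by increasing total multiplicity, and then by decreasing $r$. Initial unions are open.

The map $\mathcal F\to\mathcal Y$ is locally trivial. The space $\mathcal M$ is open in an affine bundle over $\mathcal Y$, whose fibre consists of initial values and of monic operators of order $N$ killing $f$. So the preimages $\mathcal M_\nu$ and $\mathcal F_\nu$ of the strata have the same normal coordinates, and compatible Thom isomorphisms.

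**Step 2. The strata.** We claim that $\mathcal F_\nu\simeq\mathcal P_{N-1}$, and that:

1. If some $\nu_i<n$, then $\mathcal M_\nu\to\mathcal F_\nu$ is a weak equivalence.
2. If $\nu=(n,\dots,n)$, possibly empty, this map is equivalent to $\mathcal M_{N-1}\to\mathcal P_{N-1}$, compatibly with concatenation.

Reparametrizations and multiplication by positive functions trivialize both spaces over a stratum. So fix $f$.

The kernels $\ker w_i(t)\subset\mathbb R^{i+1}$ extend smoothly across the zeros of $f$: divide $w_i$ by the appropriate power of a local coordinate. Choose smooth orthonormal vectors $p_1,\dots,p_n$ such that $p_1,\dots,p_i$ span this extended kernel. Let $\pi_i$ be the $(i+1)$st coordinate of $p_i$, normalized by $\pi_i(0)>0$. Then $|\pi_i|=|w_{i-1}|/|w_i|$. At a zero of $f$ of order $a$, the function $\pi_i$ therefore has a simple zero if $i\le a$, and is nonzero otherwise.

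Let $p=(p_1,\dots,p_n)$, and let $\bar Y$ be $Yp$ with its zero first row deleted. Its leading minors satisfy
$$W_{i+1}\,\pi_1\cdots\pi_i=f\,\bar W_i .\tag{1}$$
So $Y\mapsto\bar Y$ is an affine bundle from the fibre of $\mathcal F$ onto $\mathcal P_{N-1}$.

Enlarge the fibre of $\mathcal M$ to all smooth $Y$ in the fibre of $\mathcal F$ for which $A=Y^{-1}Y'$ is Hessenberg with positive subdiagonal. This only multiplies it by the convex group of paths in $B$ fixing $w_n$.

The data $(Y(0),A)$ range over a convex set, subject to the open condition at $t=1$. The matrix $\bar A=\bar Y^{-1}\bar Y'$ depends affinely on $A$, through $p\bar A=Ap+p'$. It is Hessenberg, and
$$\bar A_{i+1,i}=A_{i+2,i+1}\,\pi_i/\pi_{i+1}\qquad(1\le i<n).$$

Where $f\ne0$, the vectors $(1,0,\dots,0)^T,p_1,\dots,p_n$ form a basis adapted to the standard flag. There $\bar A$ can be any Hessenberg matrix with subdiagonal signs $\sigma_i=\operatorname{sign}(\pi_i/\pi_{i+1})$. Cutting off near the zeros of $f$ gives density in $L^1$. By Lemma 1, the fibre of $\mathcal M$ is equivalent to $\mathcal J_\sigma\subset\mathcal P_{N-1}$.

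At a zero of order $a<n$ the sign $\sigma_a$ changes, and Lemma 2(c) gives claim 1. At a zero of order $n$, all the ratios $\pi_i/\pi_{i+1}$ are smooth and nonzero. In case 2, therefore, $\bar Y$ defines a locally convex curve. Its flag consists of the spaces $W(f,V_{j+1})$ divided by a common factor. This description commutes with concatenation up to a positive factor, which proves claim 2.

**Step 3. A spectral sequence.** Let $\mathcal M^r$ and $\mathcal F^r$ be the open sets where $f$ has at most $rn$ zeros, counted with multiplicity. These filtrations are multiplicative.

All strata added in passing from $r-1$ to $r$ satisfy claim 1, except the last one, $(n,\dots,n)$, of codimension $r(N-2)$. On that stratum the map in homology is onto with kernel $R_{N-1}$. The Thom isomorphisms and the exact sequences of triples now show that
$$H_*(\mathcal M^r,\mathcal M^{r-1})\to H_*(\mathcal F^r,\mathcal F^{r-1})$$
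is onto. They also show that intersection with the last stratum identifies its kernel with $R_{N-1}$, shifted by $r(N-2)$.

By claim 2 this identification is multiplicative. No signs arise, because $R_{N-1}$ lies in even degrees. So the spectral sequence of the filtered pair $(\mathcal F,\mathcal M)$, shifted by one degree, is
$$E^1=R_{N-1}[v]\ \Longrightarrow\ R_N,\qquad \deg v=N-2 .$$
Here $v$ commutes with $R_{N-1}$, and we abbreviate $\bar1v$ to $v$. The differential $d^1$ is a derivation, since it is the restriction of the differential for $\mathcal M$.

Everything splits according to the signs of the $W_j(1)$. By (1), $v$ lies in the summand where $\operatorname{sign}W_j(1)=(-1)^{N-j}$.

**Step 4. Even $N$.** All of $E^1$ has even degree, so the sequence collapses and
$$P_{R_N}=P_{R_{N-1}}/(1-t^{N-2}).$$
Each $H_{*+1}(\mathcal F^r,\mathcal M^r)$ injects into $R_N$, and hence is the kernel of $H_*(\mathcal M^r)\to H_*(\mathcal F^r)$. These subspaces filter the ring $R_N$, with associated graded ring $R_{N-1}[v]$.

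Lift $v$ to a class $u_N\in R_N$ in the summand $W_{N-1}(1)<0$. Left multiplication by $u_N$ is injective, since this holds in the associated graded ring.

**Step 5. Odd $N$.** Now $n$ is even. So $E^1$, and therefore $R_N$, lies in the summand $W_1(1)>0$.

Arnold duality [SS, §5] conjugates orthogonal paths by an antidiagonal matrix and preserves positivity. In $SO_N$, the trailing $j\times j$ minor equals the leading $(N-j)\times(N-j)$ minor. So duality acts on the pair $(\mathcal P_N,\mathcal J_+)$ and exchanges the signs of $W_1(1)$ and $W_{N-1}(1)$. Hence $R_N$ also lies in the summand $W_{N-1}(1)>0$.

By (1), the class $u=u_{N-1}$ in filtration $0$ lies in the summand $W_{N-1}(1)<0$. It must therefore be killed by a differential. It has degree $N-3$, and the only classes of degree $N-2$ and positive filtration are the multiples of $v$. Thus $d^1v=cu$ with $c\ne0$.

Since $v$ has odd degree, $d^1(v^ra)$ equals $c\,v^{r-1}ua$ for odd $r$ and $0$ for even $r$. Multiplication by $u$ is injective, so
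$$E^2=\bigoplus_{r\text{ even}}v^r\,(R_{N-1}/uR_{N-1}).$$
This lies in even degrees. Therefore
$$P_{R_N}=P_{R_{N-1}}\frac{1-t^{N-3}}{1-t^{2N-4}}=\frac{P_{R_{N-2}}}{1-t^{2N-4}} .$$
Together with Step 4 and $P_{R_3}=1/(1-t^2)$, this gives the stated series.

**Step 6. Fundamental groups.** By Step 2 and induction, all components of all strata are simply connected. By general position and van Kampen's theorem, the fundamental groups of $\mathcal M$ and $\mathcal F$ are those of their dual 2-complexes. These have one cell for each component of a stratum of codimension at most $2$.

By Step 2, the map between these complexes is bijective on edges and onto on 2-cells. It is onto on vertices and identifies only the vertices $1$ and $[\xi]$ of $\mathcal M^0\simeq\mathcal M_{N-1}$. These two vertices lie in different components of $\mathcal M$, because $\bar1$ survives in the spectral sequence. So each fundamental group of $\mathcal M$ is a free factor of a fundamental group of $\mathcal F$, and is trivial. ∎

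## 4. The variety $X$

We use the following facts from [PS, Ch. 8].

- *Iwasawa factorization.* A smooth loop in $K_{\mathbb C}$ is uniquely and continuously a product $bg$, with $b$ holomorphic in the disc and $g\in\Omega K$. We call $g$ its *unitary part*.
- *Birkhoff factorization.* It is also a product $g_+g_-$, with $g_+$ holomorphic in the disc and $g_-$ holomorphic on $1<|x|<\infty$. The factors can be chosen continuously near any given loop, because the big cell is open.
- The polynomial loops in $\Omega K$ form the affine Grassmannian $K_{\mathbb C}[[x]]\backslash K_{\mathbb C}((x))$. This is an increasing union of projective varieties, weakly equivalent to $\Omega K$.

Define $\rho:\mathbb C^*\to K_{\mathbb C}$ by $\rho(e^{it})=\exp(t(F-E)/2)$. Then $\operatorname{Ad}\rho(x)\,e=xe$. Choose eigenvectors $v_1,\dots,v_N$ of weights $n/2,\dots,-n/2$, with $ev_{i+1}=v_i$.

The diagonal cocharacters of $K_{\mathbb C}$ are $x^\lambda:v_i\mapsto x^{\lambda_i}v_i$, where $\lambda_{N+1-i}=-\lambda_i$ and $\lambda_i-\lambda_{i+1}\in\mathbb Z$. Write
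$$\lambda=\rho+\mu,\qquad k_i=\mu_i-\mu_{i+1}\quad(1\le i\le m).$$
The class of $\rho$ in $Z$ is $z_0$. For even $N$, let $\zeta$ be the class of the cocharacter whose first $m$ entries are $\frac12$. Then $x^\lambda$ has class $z(k)$.

Grade $\mathfrak k=\mathfrak{so}_N(\mathbb C)$ and $\mathfrak p$ by $\rho$, and put $U=\exp\mathfrak k_{>0}$. The affine Grassmannian is the disjoint union of the orbits $S_\lambda=x^\lambda U((x))$. By [MV, Prop. 3.1], $\overline{S_\lambda}$ is the union of the $S_{\lambda'}$ with $\lambda'\ge\lambda$ in the coroot order, and $\overline{S_\lambda}\setminus S_\lambda$ is a hyperplane section. Put $X_\lambda=X\cap S_\lambda$.

**Lemma 5.** *The set $X_\lambda$ is nonempty exactly when all $k_i\ge0$. In that case $X_\lambda\cong\mathbb C^{d(k)/2}$.*

*Proof.* Matrices commuting with $e$ are polynomials in $e$, hence symmetric. So $e$ has trivial stabilizer in $K_{\mathbb C}$, and $\operatorname{ad}e:\mathfrak k_j\to\mathfrak p_{j+1}$ is injective. For $j\ge0$ it is onto, by the representation theory of $\mathfrak{sl}_2$. Therefore $u\mapsto\operatorname{Ad}(u)e$ is an isomorphism $U\to e+\mathfrak p_{\ge2}$.

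Put
$$M_j=x\operatorname{Ad}(x^{-\lambda})\,\mathfrak p_j[[x]],\qquad L_j=\operatorname{Ad}(x^{-\lambda})\,\mathfrak k_j[[x]].$$
The point $x^\lambda u$ lies in $X$ exactly when $\operatorname{Ad}(u)e\in\bigoplus M_j$. In degree one this says $e\in M_1$, which means that all $k_i\ge0$.

In that case $X_\lambda$ is the quotient of $e+\bigoplus_{j\ge2}M_j$ by $\exp\bigoplus_{j\ge1}L_j$. Choose complements $C_{j+1}$ to $[L_j,e]$ in $M_{j+1}$. Correcting one degree at a time shows that every orbit meets $e+\bigoplus C_j$ exactly once. So $X_\lambda$ is an affine space. Comparing the lattices gives
$$\dim C_{j+1}=\sum_{\alpha\text{ weight of }\mathfrak p_{j+1}}\alpha(\mu)-\sum_{\alpha\text{ weight of }\mathfrak k_j}\alpha(\mu).$$

The positive weights of $\mathfrak p$ are those of $\mathfrak k$ together with $\mu\mapsto2\mu_i$ for $i\le m$. The weights of $\mathfrak p_1$ take the values $k_1,\dots,k_m$. The total dimension is therefore $2\sum_{i\le m}\mu_i-\sum k_i=d(k)/2$. ∎

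On $X_\lambda$, the matrix $ge^ng^{-1}$ vanishes to order $n+2\mu_1$, and $2\mu_1\le d(k)$. The index of the first nonzero Fourier coefficient is locally bounded above in the uniform topology. Hence the projective varieties $\overline{X_\lambda}$ form a locally finite collection in $\Omega K$. So $X$ is closed, locally compact, and an absolute neighbourhood retract.

**Lemma 6.** *Up to homotopy, $\widehat X_h$ is $\Omega K$ with one cell of dimension $d(k)$ attached for each $k$ with $2\mu_1\le h$. Its components are simply connected, and $H_*(X)\to H_*(\widehat X_h)$ is onto.*

*Proof.* Adjoin the finitely many strata of $X\setminus X_{>h}$ one at a time, keeping the union closed. By semialgebraic triviality, the complement in $\overline{X_\lambda}$ of a large ball of $X_\lambda$ deformation retracts to $\overline{X_\lambda}\setminus X_\lambda$. So each step attaches an even-dimensional cell, up to homotopy.

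The fundamental classes of these $\overline{X_\lambda}$ give a basis of $H_*(\widehat X_h,\Omega K)$. Any class in $H_*(\Omega K)$ is carried by a compact set $C$ of polynomial loops of bounded degree. For large $j$ we have $C\rho^{4j}\subset X_{>h}$, and $\rho^4$ is null-homotopic. So this class also comes from $X$. ∎

It follows that $\widehat X\to\widehat X_h$ is $h$-connected. The homology of $\widehat X$ is free, with Poincaré series
$$|Z|\,P_{\Omega\mathrm{Spin}_N}(t)+\sum_kt^{d(k)} .\tag{2}$$

## 5. Approximate points of $X$

Let $\mathfrak s\subset\mathfrak p$ be spanned by $\bar e,\bar e^2,\dots,\bar e^n$, where the bar denotes complex conjugation. These matrices have negative degrees, and $\mathfrak p=[\mathfrak k,e]\oplus\mathfrak s$. So there is $\varepsilon_0>0$ such that every element within $\varepsilon_0$ of $e$ has the form
$$\operatorname{Ad}(\kappa)(e+q),\qquad(\kappa,q)\in K_{\mathbb C}\times\mathfrak s\ \text{ near }(1,0),\tag{3}$$
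uniquely and holomorphically. By Kostant's theorem [Ko], $q$ is a polynomial function of the characteristic polynomial of $e+q$.

Let $\mathcal N$ be the space, with the uniform topology, of pairs $(g,\Phi)$ such that:

- $g$ is a continuous loop in $K_{\mathbb C}$;
- $\Phi$ is a $\mathfrak p$-valued function, continuous on the closed disc and holomorphic inside, with $\Phi(0)=0$;
- $|\operatorname{Ad}(g^{-1})\Phi-e|<\varepsilon_0$ on the circle.

It contains $X$, via $g\mapsto(g,\operatorname{Ad}(g)e)$.

**Proposition 7.** *For finite complexes $C$ there are natural maps $[C,\mathcal N]\to[C,\widehat X]$. They preserve the class of $g$ in $Z$, and on families in $X$ they agree with the natural map $X\to\widehat X$.*

*Proof.* Let $\mathcal H_\eta$ be the set of $g\in\Omega K$ with the following two properties.

- The loop $g$ extends holomorphically to $\eta<|x|<1$.
- There is an $\mathfrak s$-valued polynomial $q$, with $|q|\le\eta$ on the disc, such that $\Phi=\operatorname{Ad}(g)(e+q)$ extends holomorphically to the disc and vanishes at $0$.

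**Step 1. Compactness.** Every $g_0\in X$ has a closed neighbourhood in $\Omega K$ in which any sequence $g_j\in\mathcal H_{\eta_j}$, $\eta_j\to0$, has a subsequence converging to a point of $X$. Call such a neighbourhood *good*.

Indeed, take a small neighbourhood and large $j$. By the maximum principle, $\Phi_j$ is close to $\operatorname{Ad}(g_0)e$ on the whole disc. Apply (3) to $\operatorname{Ad}(g_0^{-1})\Phi_j$ on the annulus $\frac12\le|x|\le1$. The resulting holomorphic function $\kappa_j$ equals $g_0^{-1}g_j$ on the circle, by uniqueness in (3), and hence on the annulus. So the $g_j$ are uniformly bounded there.

By Schwarz reflection and Montel's theorem, a subsequence converges near the circle to some $g\in\Omega K$. Then $\Phi_j\to\Phi$ uniformly on the disc, and $\Phi=\operatorname{Ad}(g)e$ near the circle. The orbit $K_{\mathbb C}\,e\cong K_{\mathbb C}$ is Zariski open in its closure. Therefore $g$ extends meromorphically to the disc, with finitely many poles.

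Repeat the argument with $g$ in place of $g_0$, on the disc minus small discs around $0$ and the poles. It shows that $g_j\to g$ uniformly there. Since $g_j$ is holomorphic on $\eta_j<|x|<1$, the maximum principle excludes poles of $g$ other than $0$. By reflection, $g$ is a polynomial loop, so $g\in X$.

**Step 2. Maps $\mathcal H_\eta\to\widehat X_h$.** Fix a retraction $r$ of an open neighbourhood $V_0$ of $X$ onto $X$. Shrink $V_0$ so that $g$ and $r(g)$ are joined by pointwise shortest geodesics.

Call a pair of open sets $V,O\subset\Omega K$ *admissible* if $X\subset V\subset V_0$, if $r(V\cap O)\subset X_{>h}$, and if finitely many good neighbourhoods cover the complement of $O$.

Such pairs exist. The closure $C_h$ of $X\setminus X_{>h}$ is compact, so it lies in the interior of a finite union $W$ of good neighbourhoods. Take
$$O=\Omega K\setminus W,\qquad V=\{g\in V_0:\ g\in\operatorname{int}W\ \text{ or }\ r(g)\notin C_h\}.$$

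The union $V\cup O$ is the homotopy pushout of $V\leftarrow V\cap O\to O$. The retraction on $V$, the inclusion on $O$, and the geodesic homotopy define a map $V\cup O\to\widehat X_h$. By Step 1, $\mathcal H_\eta\subset V\cup O$ for small $\eta$.

Intersections of admissible pairs are admissible, and a pair admissible for $h+1$ is admissible for $h$. So, for small $\eta$ and up to homotopy, these maps are independent of the choices and compatible as $h$ varies. On $X$ they give the natural map.

**Step 3. Moving a family into $\mathcal H_\eta$.** Given a family $(g,\Phi)$ in $\mathcal N$, approximate $\Phi$ by polynomials of bounded degree, using Fejér means. By (3), replace $g$ by $g\kappa$ so that $\Phi=\operatorname{Ad}(g)(e+q)$.

Now $q$ is a polynomial in $x$ of bounded degree. By the inverse function theorem, $g$ is analytic and depends continuously on the parameter in the $C^\infty$ topology.

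Write $g=g_+g_-$. The function $\operatorname{Ad}(g_-)(e+q)$ is holomorphic outside the circle and equals $\operatorname{Ad}(g_+^{-1})\Phi$ on it. So it extends to an entire function $\Phi_-$ vanishing at $0$.

For $R\ge1$ and $0<\tau\le1$, let $g_{R,\tau}$ be the unitary part of $g_-(Rx)\rho(\tau)$. Two choices of $g_-$ differ by an entire left factor. Hence $g_{R,\tau}$ is well defined and continuous in all parameters. With $q_\tau=\tau\operatorname{Ad}(\rho(\tau)^{-1})q$ we have
$$\operatorname{Ad}\big(g_-(Rx)\rho(\tau)\big)\big(e+q_\tau(Rx)\big)=\tau\,\Phi_-(Rx).$$
Since $\mathfrak s$ has negative degrees, $q_\tau\to0$ as $\tau\to0$. So $g_{R,\tau}\in\mathcal H_\eta$ if $R\ge1/\eta$ and $\tau$ is small enough, locally uniformly in $R$.

Compose with the map of Step 2. Applying the same construction to $C\times[0,1]$ shows that the resulting class depends only on the homotopy class of the family. For a family in $X$ we can take $q=0$ and $g_-=g$, and then $g_{R,\tau}$ is a homotopy inside $X$. Finally, $[C,\widehat X]=[C,\widehat X_h]$ for large $h$. ∎

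## 6. Curves and harmonic maps

Let $G=PSL_N(\mathbb R)$, so that $G/K$ is simply connected and nonpositively curved. Write $x=e^{iw}$ with $w=t+is$, $s\ge0$. We use three known facts.

**(H1)** A smooth map $S^1\to G/K$ has a unique smooth harmonic extension to the disc [Ha]. If $u$ is harmonic and $u'$ has tension field $\tau(u')$, then $\Delta\operatorname{dist}(u,u')\ge-|\tau(u')|$ in the weak sense. This is the convexity of the distance function; see [SY].

**(H2)** Let $\Gamma$ be a local lift to $G$ of a map $u$. The skew part of $\Gamma^{-1}d\Gamma$ is a connection on the $K$-bundle $u^*G$, and it makes the complexified bundle holomorphic. The map $u$ is harmonic exactly when the $(1,0)$-component $\theta$ of the symmetric part is holomorphic. The form $\theta$ is called the Higgs field.

**(H3)** Take a holomorphic bundle on the closed disc with a holomorphic Higgs field $\theta$. Every smooth Hermitian metric on the boundary extends to a unique smooth metric $\mathsf h$ for which $\nabla_{\mathsf h}+\theta+\theta^*$ is flat ([D]; see also [LM]). For two solutions of this equation, $\log\operatorname{tr}(\mathsf h_0^{-1}\mathsf h)$ is subharmonic [Si, Lemma 3.1].

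Both Dirichlet problems have invertible linearizations, so their solutions depend continuously on the data.

For $\delta>0$ use the scaled coordinates $T=t/\delta$ and $S=s/\delta$. The model solution is the totally geodesic hyperbolic plane
$$u_0(T,S)=\exp(TF)\,(1+S)^{-H/2}K .$$
The displayed frame has logarithmic derivative $(F\,dT-\frac12H\,dS)/(1+S)$. So its Higgs field is $e\,dw/(4\delta(1+S))$. After right multiplication by $\rho(1+S)^{-1}$ the frame is holomorphic, and the Higgs field becomes $e\,dw/(4\delta)$.

Let $\mathcal Z$ be the space of pairs $(\Gamma,\delta)$, where $0<\delta\le\delta_0$ and $\Gamma:\mathbb R/2\pi\mathbb Z\to G$ is smooth, with
$$\Gamma^{-1}\partial_T\Gamma=F+\beta,\qquad|\beta|+|\partial_T\beta|\le\delta^{1/3}.$$

Given such a pair, let $u$ be the harmonic extension of $\Gamma K$. Its holomorphic bundle has a unique trivialization in which the boundary frame $\Gamma$ is a loop $g\in\Omega K$. This is the case $\theta=0$ of (H3), so the trivialization depends continuously on the data. In it, write $\theta=\Phi\,dw/(4\delta)$. Then $\Phi$ is holomorphic, and $\Phi(0)=0$ because $dw=dx/(ix)$. The pair $(g,\Phi)$ is unchanged by left translation of $\Gamma$.

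**Lemma 8.** *If $\delta_0$ is small, then $(\Gamma,\delta)\mapsto(g,\Phi)$ maps $\mathcal Z$ into $\mathcal N$.*

*Proof.* All estimates below are uniform in $\Gamma$. Translate so that an arbitrary boundary point is $T=0$ and $\Gamma(0)=1$. Lift $u$ to the half-plane, and put $D=\operatorname{dist}(u,u_0)$. This function is subharmonic and grows at most logarithmically. It is therefore bounded by the Poisson integral of its boundary values.

Put $\ell=\delta^{-1/(30N)}$. Since $\operatorname{Ad}\exp(TF)$ is a polynomial in $T$ of degree less than $2N$, variation of constants gives
$$D(T,0)\le C\delta^{1/3}\ell^{4N+1}\le C\delta^{1/6}\qquad(|T|\le\ell).$$
We also have $\operatorname{dist}(\exp(TF)K,K)\le C\log(2+|T|)$. Applying these two estimates on consecutive intervals of length $\ell$ gives
$$D(T,0)\le C|T|\,\ell^{-1}\log\ell\qquad(|T|\ge\ell).$$
By periodicity, $D(T,0)\le C/\delta+C\log(2+|T|)$ for all $T$.

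Split the Poisson integral at $|T|=\ell$ and $|T|=\delta^{-2}$. This yields
$$D(0,1)\le C\big(\delta^{1/6}+\ell^{-1}\log^2\delta+\delta\big)=o(1)\qquad(\delta\to0).$$

Now put $\tilde u=\Gamma(t)(1+S)^{-H/2}K$ on the annulus $0\le S\le1$. We have just shown that $\operatorname{dist}(u,\tilde u)=o(1)$ on $S=1$. This distance vanishes on $S=0$, and $\tilde u$ has tension $O(\delta^{1/3})$ in the scaled coordinates. By (H1) and the maximum principle,
$$\operatorname{dist}(u,\tilde u)\le o(1)\,S .$$
So the scaled first derivatives of $u$ and $\tilde u$ differ by $o(1)$ on the boundary. This says that $\operatorname{Ad}(g^{-1})\Phi=e+o(1)$. ∎

Let $\mathcal C$ be the space of smooth $\gamma:\mathbb R\to\mathbb R^N$ with $\gamma(t+2\pi)=\pm\gamma(t)$, with positive Wronskian, and with Wronski matrix $I$ at $t=0$. It is weakly equivalent to $\bigsqcup_{z\in Z}\mathcal L(z)$.

Put $c_j=(F_{21}F_{32}\cdots F_{j+1,j})^{-1}$. For $\gamma\in\mathcal C$, consider
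$$\Gamma_{\gamma,\delta}=(\gamma,\ c_1\delta\gamma',\ \dots,\ c_n\delta^n\gamma^{(n)}),$$
viewed as a loop in $G$. Its logarithmic $T$-derivative differs from $F$ only in the last column, modulo scalars. The entries of that column are constant multiples of $\delta^ja_j(t)$, $1\le j\le N$, where $\gamma^{(N)}=\sum a_j\gamma^{(N-j)}$.

So any family in $\mathcal C$ gives a family in $\mathcal Z$ for all small $\delta$. By Lemma 8, we obtain natural maps
$$[C,\mathcal C]\to[C,\mathcal N].\tag{4}$$
The loops $g$ and $\Gamma$ have the same class in $Z$, because the trivialization extends over the disc. For $\Gamma_{\gamma,\delta}$, this is the class of the Frenet frame of $\gamma$.

**Lemma 9.** *Every family in $X\subset\mathcal N$ lies, up to homotopy, in the image of (4).*

*Proof.* For $g$ in the family, give the trivial bundle $\mathbb C^N$ the holomorphic Higgs field $\theta=\operatorname{Ad}(g)e\,dw/(4\delta)$. Solve (H3) with $\mathsf h=I$ on the boundary.

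Since $\theta$ is symmetric, uniqueness makes $\mathsf h$ compatible with the standard bilinear form. The flat connection is therefore real and traceless, and it develops to a harmonic map into $G/K$. The boundary frame $g$ develops to a loop $\Gamma$ in $G$, which we normalize by $\Gamma(0)=1$. By construction, the pair associated with $(\Gamma,\delta)$ is exactly $(g,\operatorname{Ad}(g)e)$.

*Estimating $\Gamma$.* On the punctured disc, let $\mathsf h_0$ be the metric for which the frame $g(x)\rho(1+S)$ is orthonormal. This is the model solution. The function
$$\varphi=\log\big(\operatorname{tr}(\mathsf h_0^{-1}\mathsf h)/N\big)$$
is subharmonic and vanishes at $s=0$. As $s\to\infty$ it is at most $as+o(s)$, where $a$ depends only on a bound for the degrees of the loops $g$. By the maximum principle, $\varphi\le as$ everywhere.

Both metrics have determinant $1$. Hence, in the $\mathsf h_0$-orthonormal frame,
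$$\psi:=\mathsf h_0^{-1}\mathsf h-I=O(\delta^{1/2})\qquad(0\le S\le2).$$
In the scaled coordinates, $\psi$ vanishes on $S=0$ and satisfies a system $\Delta\psi=Q(S,\psi,\nabla\psi)$. Here $Q$ is smooth and independent of $g$ and $\delta$, and
$$|Q|\le C(|\psi|+|\nabla\psi|+|\nabla\psi|^2).$$
In the local $W^{2,p}$ estimates, the quadratic term is absorbed using $\|\nabla\psi\|_{2p}^2\le C\|\psi\|_\infty\|\psi\|_{W^{2,p}}$. Schauder estimates then show that every derivative of $\psi$ is $O(\delta^{1/2})$ on $0\le S\le1$. Consequently
$$\Gamma^{-1}\partial_T\Gamma=F+O(\delta^{1/2}),$$
with the same bound for each $T$-derivative of the error. In particular $(\Gamma,\delta)\in\mathcal Z$ for small $\delta$.

*Producing curves.* Let $\gamma$ be the first column of the lift of $\Gamma$ to $SL_N(\mathbb R)$ that starts at $I$. Repeated differentiation gives
$$\Gamma_{\gamma,\delta}=\Gamma\,(I+O(\delta^{1/2})),$$
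again with derivatives. So $\gamma$ is locally convex. For a fixed small $\delta$, linear interpolation of the last factor joins $\Gamma$ to $\Gamma_{\gamma,\delta}$ inside $\mathcal Z$.

Keep $\gamma$ fixed and let $\delta'\le\delta$. The error term of $\Gamma_{\gamma,\delta'}$, together with its scaled derivative, is at most
$$C\delta^{1/2}(\delta'/\delta)\le(\delta')^{1/3}.$$
So $(\Gamma_{\gamma,\delta'},\delta')$ stays in $\mathcal Z$ as $\delta'$ decreases. After a left translation, $\gamma$ belongs to $\mathcal C$. Its image under (4) is thus homotopic to the given family. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Compose (4) with Proposition 7. Apply the result to the finite subcomplexes of a countable CW model of $\mathcal C$, and use homotopy extension. This gives a map $\Psi$ from that model to $\widehat X$ which preserves the label $z$. By Lemmas 6 and 9, $\Psi$ is onto in homology over every field.

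By Lemma 3 and Proposition 4,
$$\sum_{z\in\mathcal Q}\big(P_{\mathcal L(z)}-P_{\Omega\mathrm{Spin}_N}\big)=\sum_kt^{d(k)} .$$
By Lemma 2(a), every summand on the left has nonnegative coefficients. By (2) and the surjectivity of $\Psi_*$, the summands with $z\in Z$ already account for the whole right side.

So $\Psi$ is a homology isomorphism over every field, and hence over $\mathbb Z$. All components on both sides are simply connected, so $\Psi$ is a weak equivalence. The statements about cells and homology follow from Lemma 6. ∎

The same count shows that the summands with $z\in\mathcal Q\setminus Z$ vanish. This recovers the theorem of Goulart and Saldanha that $\mathcal L(z)\simeq\Omega\mathrm{Spin}_N$ for these $z$.

**Proof of Corollary B.** By [SS], it suffices to consider $z\in\mathcal Q$. The noncentral elements give one homeomorphism class.

For central $z$, consider the lowest degree in which $\mathcal L(z)$ has more homology than $\Omega\mathrm{Spin}_N$. For $z_0$ and $-z_0$ this degree is $0$ and $2$. For even $N$ and $z=z_0\zeta,\,-z_0\zeta$ it is $N-2$ and $N$. These degrees are distinct unless $N=4$, which gives the first claim.

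Prescribing the final frame in $SO_N$ gives the space $\mathcal L(z)\sqcup\mathcal L(-z)$. The same invariant distinguishes the pair $\pm z_0$, the pair $\pm z_0\zeta$, and the noncentral pairs. ∎

**Proof of Corollary C.** Let $N\ge5$, and use rational coefficients. In the nonconvex component of $\mathcal L(z_0)$, the group $H^2$ is spanned by the ample class $\omega$ pulled back from $\Omega K$. There is exactly one extra 4-cell, namely $X_\lambda$ with $(\mu_1,\dots,\mu_m)=(2,0,\dots,0)$.

A wedge decomposition would contain a copy of $S^4$, so $\omega\cap:H_6\to H_4$ would not be onto. We show that it is onto. This holds on $H_*(\Omega\mathrm{Spin}_N)$, whose dual is a polynomial ring. It remains to reach the class of $X_\lambda$ modulo $H_4(\Omega K)$.

Let $\lambda'$ correspond to $(1,1,0,\dots,0)$, so that $X_{\lambda'}\cong\mathbb C^3$. We claim that $X_\lambda\subset\overline{X_{\lambda'}}$.

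Define a loop $l_\varepsilon$ in $K_{\mathbb C}$ by
$$v_1\mapsto x^2v_1+\varepsilon xv_2,\qquad v_2\mapsto v_2,$$
acting dually on $\langle v_{N-1},v_N\rangle$ and fixing the other $v_i$. The matrix $\operatorname{Ad}(l_\varepsilon)e$ acts by
$$v_1\mapsto-\varepsilon xv_1-\varepsilon^2v_2,\qquad v_2\mapsto x^2v_1+\varepsilon xv_2,\qquad v_3\mapsto v_2 .$$
Its remaining entries are constant or determined by symmetry, so it is polynomial in $x$.

For $c\in\mathbb C[x]$, let $u_\varepsilon$ be the polynomial loop in $U$ with
$$\operatorname{Ad}(u_\varepsilon)e=e+\operatorname{Ad}(l_\varepsilon^{-1})(c\,e^n).$$
It exists and is continuous in $\varepsilon$, because the last term has degrees at least $N-3\ge2$.

The unitary part of $l_\varepsilon u_\varepsilon\rho$ lies in $X$. For $\varepsilon\ne0$ it lies in $X_{\lambda'}$, since $l_\varepsilon v_1$ vanishes to order one and $l_\varepsilon$ has determinant $x^2$ on $\langle v_1,v_2\rangle$. For $\varepsilon=0$ it runs through all of $X_\lambda$ as $c$ varies, because for this $\lambda$ only the top complement $C_n$ in Lemma 5 is nonzero. This proves the claim.

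The class $\omega\cap[\overline{X_{\lambda'}}]$ is represented by an effective divisor whose support is $\overline{X_{\lambda'}}\setminus X_{\lambda'}$. So $\overline{X_\lambda}$ occurs in it with positive multiplicity. Since $\lambda-\lambda'$ is a simple coroot, the other components miss the open set $\bigcup_{\lambda''\le\lambda}X_{\lambda''}$. Restricting to the Borel–Moore homology of this open set shows that the coefficient of $X_\lambda$ is positive. ∎

## References

The references are cited from memory.

- [AGS] E. Alves, V. Goulart, N. Saldanha, *Homotopy type of spaces of locally convex curves in the sphere $S^3$*.
- [D] S. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).
- [GS] V. Goulart, N. Saldanha, *A CW complex homotopy equivalent to spaces of locally convex curves*.
- [Ha] R. Hamilton, *Harmonic maps of manifolds with boundary*, Lecture Notes in Math. 471 (1975).
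- [Ko] B. Kostant, *Lie group representations on polynomial rings*, Amer. J. Math. 85 (1963).
- [L] J. Little, *Nondegenerate homotopies of curves on the unit 2-sphere*, J. Differential Geom. 4 (1970).
- [LM] Q. Li, T. Mochizuki, *Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces*, §2.
- [MV] I. Mirković, K. Vilonen, *Geometric Langlands duality and representations of algebraic groups over commutative rings*, Ann. of Math. 166 (2007).
- [PS] A. Pressley, G. Segal, *Loop groups*, Oxford, 1986.
- [Sa] N. Saldanha, *The homotopy type of spaces of locally convex curves in the sphere*, Geom. Topol. 19 (2015).
- [Sh] M. Shapiro, *Topology of the space of nondegenerate curves*, Izv. Ross. Akad. Nauk Ser. Mat. 57 (1993).
- [Si] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).
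- [SS] N. Saldanha, B. Shapiro, *Spaces of locally convex curves in $S^n$ and combinatorics of the group $B^+_{n+1}$*.
- [SY] R. Schoen, S.-T. Yau, *Compact group actions and the topology of manifolds with non-positive curvature*, Topology 18 (1979).
- [V] V. Vassiliev, *Complements of discriminants of smooth maps*, AMS, 1992, Ch. III.
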